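\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\hel}{hel}
\DeclareMathOperator{\tv}{tv}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\hU}{\widehat{U}}

\title{On the automorphism group of a primitive coherent configuration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{coherent configuration, automorphism group, Cameron scheme, edge expansion}

\begin{document}

\begin{abstract}
A Cameron sandwich is an association scheme lying between a tensor power of a Johnson scheme and the corresponding Cameron scheme. A conjecture of Babai, as corrected by Eberhard, states that any other primitive coherent configuration on \(n\) points has at most \(\exp(C(\log n)^C)\) automorphisms. We prove this conjecture. The best bound in the literature, due to Sun and Wilmes, is \(\exp(O(n^{1/3}(\log n)^{7/3}))\). As a first step we show that if the automorphism group has no base of polylogarithmic size, then every nondiagonal relation of valency \(k\) has edge expansion at least \(k/(C(\log n)^3)\). The classification of finite simple groups is not used.
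\end{abstract}

\maketitle

\section{Introduction}

Bounding the order of a primitive permutation group in terms of its degree \(n\) is one of the oldest problems of group theory. Cameron~\cite{cameron} deduced from the classification of finite simple groups (CFSG) that the order is quasipolynomial in \(n\), apart from explicit exceptions built from alternating groups. At about the same time Babai~\cite{babai} obtained the bound \(\exp(4\sqrt{n}(\log n)^2)\) for groups which are not doubly transitive. His argument is combinatorial, and it applies to the automorphism group of any primitive coherent configuration of rank at least three, although such a group need not even be transitive. In this generality the strongest result so far is the following.

\begin{proposition}[\cite{sunwilmes}]
A primitive coherent configuration on \(n\) points has at most \(\exp(O(n^{1/3}(\log n)^{7/3}))\) automorphisms, unless it comes from a complete, a triangular or a lattice graph.
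\end{proposition}

Let \(V\) consist of all \(e\)-tuples of \(a\)-element subsets of an \(m\)-element set, and attach to points \(x,y\in V\) the vector \((|x_1\setminus y_1|,\dots,|x_e\setminus y_e|)\). A coherent configuration on \(V\) is a \emph{Cameron sandwich} if this vector determines the relation containing \((x,y)\), and the relation determines the vector up to the order of its entries. The automorphism group of a sandwich contains \(\Sym(m)^e\). Babai~\cite[Conjecture~12.1]{babaiICM} predicted that the only primitive coherent configurations with more than quasipolynomially many automorphisms are the orbital configurations of Cameron's exceptional groups. Eberhard found sandwiches which are not of this form, and amended the prediction.
\medskip

\noindent\textbf{Conjecture.} (Babai, Eberhard~\cite{eberhard}) \emph{A primitive coherent configuration on \(n\) points is a Cameron sandwich or has at most \(\exp(O((\log n)^{O(1)}))\) automorphisms.}
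\medskip

For distance-regular graphs, Kivva~\cite{kivva} and Pyber and Skresanov~\cite{ps} bounded the minimal degree and the thickness of the automorphism group. The paper~\cite{ps} also bounds its order quasipolynomially, provided that the group is edge-transitive on the graph and on its distance-2 graph. We prove the conjecture in full.

\begin{theorem}\label{main}
There is a universal constant \(C\) such that every primitive coherent configuration \(\X\) on \(n\) points is a Cameron sandwich or satisfies
\[ |\Aut(\X)|\leq \exp\bigl(C(\log n)^C\bigr). \]
\end{theorem}

The first statement below is the transitivity conjecture emphasized by Pyber, see~\cite{eberhard}, and it is immediate from the theorem. The second was derived from the sandwich conjecture in~\cite{eberhard}, where the exponent \(1/8\) is shown to be attained.

\begin{corollary}
Let \(\X\) be a primitive coherent configuration on \(n\) points. If \(\Aut(\X)\) is intransitive, then its order is quasipolynomial in \(n\). If \(\X\) is not the orbital configuration of a group, then \(|\Aut(\X)|\leq\exp(O(n^{1/8}\log n))\).
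\end{corollary}

The edge-transitivity assumptions can also be dropped from the order bound of~\cite{ps}. Indeed, if the scheme of such a graph is a sandwich, then the thickness bound of~\cite{ps} forces \(m=O((\log n)^7)\).

The proof has two main parts. A central tool in~\cite{ps} is the lower bound \(k/(2d)\) for the edge expansion of a relation of valency \(k\) and diameter \(d\). In a general primitive coherent configuration the diameter can be large. We show that this does not happen in the presence of many automorphisms.

\begin{theorem}\label{expand}
There is a universal constant \(C\) with the following property. Let \(\X\) be a primitive coherent configuration on \(n\) points and let \(T\geq C(\log n)^3\). Then either \(\Aut(\X)\) has a base of size at most \(CT(\log n)^3\), or both of the following hold:
\begin{enumerate}
\item some relation has valency at least \((1-1/T)n\);
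\item for every nondiagonal relation \(R\) of valency \(k_R\) and every set \(S\) of at most \(n/2\) points, at least \(|S|k_R/(C(\log n)^3)\) arcs of \(R\) leave \(S\).
\end{enumerate}
\end{theorem}

The second part deals with abelian groups.

\begin{theorem}\label{abelian}
If a primitive coherent configuration \(\X\) on \(n\) points is not a Cameron sandwich, then every abelian subgroup of \(\Aut(\X)\) has order at most \(\exp(C(\log n)^C)\), for a universal constant \(C\).
\end{theorem}

Here we attach to each point \(x\) the group \(U_x\) of characters which are trivial on its stabilizer. The key fact is an exchange property (Lemma~\ref{exchange}): if \(z\) and \(x\) are as similar as two distinct points can be, and \(y\) is related to \(z\) but generic with respect to \(x\), then often \(U_z\leq U_x+U_y\). Repeated exchanges produce more characters than there are points, unless the points behave like sets in which one element at a time can be replaced. In that case we recognize a sandwich.

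Several ideas are borrowed. Entropy estimates for random walks such as Lemma~\ref{smooth} go back to~\cite{kv,bdky}, and eigenvector martingales are used as in~\cite{lp}. Fixing a few points to destroy correlations is modelled on~\cite{brs}. Lemma~\ref{chain} is a relative of the doubling arguments for Steiner designs~\cite{bw,cst} and for two-query locally decodable codes~\cite{gkst}. Our cliques are those of Metsch~\cite{metsch} and Sun and Wilmes~\cite{sunwilmes}. Theorem~\ref{main} follows at once from Theorem~\ref{abelian} and Pyber's theorem~\cite{pyberAb} on large abelian subgroups, but the latter rests on CFSG. We avoid it with the halving and splitting method of~\cite{babai2tr,pyber2tr,ps}. We have not tried to optimize the exponents.

Section~\ref{prel} collects notation and basic facts. Theorem~\ref{expand} is proved in Section~\ref{sexpand}, Theorem~\ref{abelian} in Section~\ref{sabelian}, and Theorem~\ref{main} in Section~\ref{smain}.

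\section{Preliminaries}\label{prel}

Logarithms \(\log\) are in base~2, we assume \(n\geq2\), and all implied constants are universal.

\subsection{Coherent configurations}

A homogeneous coherent configuration \(\X\) on an \(n\)-element set \(V\) is a partition of \(V\times V\) into \emph{relations}, with the following properties~\cite{ponom}. The diagonal is a relation, and so is the transpose \(R^T\) of any relation \(R\). If \(r(x,y)\) denotes the relation containing \((x,y)\), then the number of \(w\) with prescribed \(r(x,w)\) and \(r(w,y)\) depends only on \(r(x,y)\). Hence the matrices whose \((x,y)\)-entry depends only on \(r(x,y)\) form an algebra \(\mathcal A\). We refer to these facts as \emph{coherence}. The configuration is \emph{primitive} if its nondiagonal relations are connected, and from now on \(\X\) is primitive.

We call the elements of \(R\) \emph{arcs}, and put \(R(x)=\{y\mid (x,y)\in R\}\) and \(k_R=|R(x)|\). Since \(k_{R^T}=k_R\), as many arcs of \(R\) enter any set as leave it.

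A point \(w\) \emph{distinguishes} \(x\) and \(y\) if \(r(x,w)\neq r(y,w)\). Then no automorphism fixing \(w\) maps \(x\) to \(y\). The proportion \(\rho(x,y)\) of such points is a metric, and it depends only on \(r(x,y)\). We often use the following sampling principle from~\cite{babai}: if a random sample accomplishes each of at most \(n^2\) tasks with probability at least \(p\), then some \(O(p^{-1}\log n)\) samples accomplish all of them.

\subsection{Random walks}

For a nondiagonal relation \(R\) with adjacency matrix \(A_R\), set
\[ P_R=\tfrac12 I+\tfrac1{4k_R}(A_R+A_R^T). \]
This is a symmetric stochastic matrix in \(\mathcal A\). Let \(1-g(R)\) be its second largest eigenvalue. Evaluating the quadratic form of \(I-P_R\) on the indicator of a set \(S\), we see that
\begin{equation}\label{gap}
\text{if } |S|\leq n/2, \text{ then at least } g(R)|S|k_R \text{ arcs of } R \text{ leave } S.
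\end{equation}
We write \(K_x\) for the \(x\)-th row of a matrix \(K\). For probability vectors \(p,q\) let \(\hel(p,q)=\|\sqrt p-\sqrt q\|_2\) and \(\tv(p,q)=\frac12\|p-q\|_1\). Recall that \(\tv\leq\hel\) and that \(\hel^2\) is at most the Kullback--Leibler divergence.

\begin{lemma}\label{smooth}
\begin{enumerate}
\item If \(P=P_R\), \((x,y)\in R\) and \(t\geq1\), then \(\hel(P^t_x,P^t_y)^2\leq 12(\ln n)/t\).
\item For any set \(\mathcal S\) of nondiagonal relations there is a product \(K\) of \(O(\log n)\) matrices \(P_R\), \(R\in\mathcal S\), such that \(\tv(K_x,K_y)\leq1/4\) whenever \(r(x,y)\in\mathcal S\).
\end{enumerate}
\end{lemma}
\begin{proof}
The rows of a stochastic matrix \(K\in\mathcal A\) have a common entropy \(\Ent(K)\leq\ln n\). The increment \(D=\Ent(PK)-\Ent(K)\) is the average divergence of \(K_y\) from \((PK)_x\), with weights \(P(x,y)\). The point \(y=x\) has weight \(1/2\). The points of \(R(x)\) have total weight at least \(1/4\), and by coherence they all give the same value of \(\hel(K_y,(PK)_x)\). Thus for \((x,y)\in R\)
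\[ \hel(K_x,K_y)^2\leq(\sqrt{2D}+\sqrt{4D})^2\leq12D. \]
For \(K=P^t\), the increment is the mutual information between the positions at times \(1\) and \(t+1\) of a walk from a fixed point. It is nonincreasing in \(t\), so it is at most \((\ln n)/t\). This gives~(1). For~(2), start with \(K=I\) and replace \(K\) by \(P_RK\) as long as some \(R\in\mathcal S\) has increment greater than \(1/200\).
\end{proof}

\subsection{Dominant relations}

Let \(n-k\) be the largest valency of a relation and put \(\gamma=k/n\). Suppose that \(\gamma\leq1/100\). The relation of largest valency is then symmetric. We call its pairs \emph{far} and all other pairs \emph{near}. The set \(N(x)\) of points near \(x\) contains \(x\) and has size \(k\). By primitivity, \(N(x)\neq N(y)\) for \(x\neq y\).

For a far pair \((x,y)\), the numbers \(\mu=|N(x)\cap N(y)|\) and \(|R(x)\cap N(y)|\) do not depend on the pair. Summing over \(y\) gives
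\begin{equation}\label{mu}
\mu\leq2\gamma k,\qquad |R(x)\cap N(y)|\leq2\gamma k_R.
\end{equation}
If \((x,z)\) is an arc of a nondiagonal relation \(R\) and \(y\in N(z)\setminus N(x)\), then the second number is positive. So \(k_R\geq1/(2\gamma)\), and if the rank is at least three then also \(k\geq1/(2\gamma)\). In the same way as~\eqref{mu}, for a doubly stochastic \(K\in\mathcal A\) we have
\begin{equation}\label{stay}
K_x(N(y))\leq2\gamma \quad\text{whenever } x \text{ is far from } y.
\end{equation}

\section{Proof of Theorem~\ref{expand}}\label{sexpand}

The first lemma will provide the dominant relation.

\begin{lemma}\label{mixing}
Let \(1\neq H\leq\Aut(\X)\), and suppose that \(\rho(x,x^h)\leq\epsilon\) for all \(x\in V\) and \(h\in H\). Then \(\gamma=O(\epsilon(\log n)^2)\).
\end{lemma}
\begin{proof}
Let \(K\) be given by Lemma~\ref{smooth}(2) for the set \(\mathcal S\) of nondiagonal relations \(r(x,x^h)\). For a function \(f\) on \(V\) put \(\osc f=\max_{x,h}|f(x)-f(x^h)|\), and let \(\bar f\) be its average over \(H\). Then \(K\bar f\) is \(H\)-invariant and \(|f-\bar f|\leq\osc f\), so \(\osc(Kf)\leq\frac12\osc f\).

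It follows that \(M=K^{\lceil\log n\rceil}\) satisfies \(\tv(M_x,M_{x^h})\leq1/n\) for all \(x,h\). By coherence this bound holds on all arcs of some nondiagonal relation, and by connectivity \(\tv(M_x,M_y)<1\) for all \(x,y\). So any two rows of \(M\) have intersecting supports, and any two points are joined by \(O((\log n)^2)\) arcs from \(\mathcal S\). Thus \(\rho=O(\epsilon(\log n)^2)\) everywhere. Finally, the mean value of \(\rho\) is \(1-\sum_R(k_R/n)^2\geq\gamma\).
\end{proof}

\begin{lemma}\label{halo}
Let \(\gamma\leq1/100\) and \(m\geq1\). Let \(Y\) consist of the near pairs \((w,z)\) for which some \(w'\) is far from \(z\) and satisfies \(|N(w)\setminus N(w')|\leq m\). Then \(Y\) is a union of relations and \(|Y(w)|=O(m\log n)\).
\end{lemma}
\begin{proof}
The first claim is coherence. Apply Lemma~\ref{smooth}(2) to the nondiagonal relations on which the metric \(|N(w)\setminus N(w')|\) is at most \(m\). If \((w,z)\in Y\), then \(K_w(N(z))\leq1/4+2\gamma\leq1/2\) by~\eqref{stay}. Hence
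\[ \tfrac12|Y(w)|\leq\sum_{z\in N(w)}\bigl(1-K_w(N(z))\bigr)=\sum_uK(w,u)\,|N(w)\setminus N(u)|=O(m\log n). \qedhere \]
\end{proof}

Next we show that a few neighborhoods in any relation distinguish all pairs of points.

\begin{lemma}\label{exit}
There is a universal \(c>0\) such that the following holds if \(\gamma\leq c/(\log n)^3\). For every nondiagonal relation \(R\) and all \(w\neq w'\), at least \(cn/\log n\) points have an \((R\cup R^T)\)-neighbor in \(N(w)\setminus N(w')\).
\end{lemma}
\begin{proof}
As \(n\geq1/\gamma\), we may assume that \(n\) is large. Let \(z_0,z_1,\dots\) be the walk with matrix \(P=P_R\), and let \(\tau\) be the first time at which it is outside \(N(w)\). We claim that
\begin{equation}\label{exitclaim}
\text{if } z_0\in N(w)\setminus N(w'), \text{ then } \Pr[z_{\tau-1}\notin N(w')]\geq1/2.
\end{equation}
Assume this, and take \(Y\) from Lemma~\ref{halo} with \(m=|N(w)\setminus N(w')|\). Choose \(z_0\) uniformly in \(Y(w)\). It lies in \(N(w)\setminus N(w')\) with probability \(\Omega(1/\log n)\). By coherence and induction on \(s\), given the relations \(r(w,z_0),\dots,r(w,z_s)\), the point \(z_s\) is uniform among the points in the last of these relations to \(w\). So \(z_\tau\) is uniform in \(V\setminus N(w)\), and the lemma follows from~\eqref{exitclaim}.

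To prove the claim we find a short, predictable sequence of times which is likely to contain \(\tau-1\). For \(z\in N(w)\) let \(\nu(z)\) be the least \(t\) with \(\Pr_z[\tau\leq t]\geq1/2\). The standard bound for hitting times gives \(\nu(z)=O(n^3)\). Put \(J=C(\log n)^2\) for a large constant \(C\), and \(\ell(z)=\max\{1,\lfloor\nu(z)/J\rfloor\}\).

Suppose that \(\ell(z)>1\), and let \(t=\nu(z)-1\). For the walk from \(z\), the martingale \(P^{t-s}_{z_s}(N(w))\), \(0\leq s\leq\ell(z)\), starts above \(1/2\). Its increments are \(O(\sqrt{(\log n)/t})\) by Lemma~\ref{smooth}(1), and at time \(\tau\) it is at most \(2\gamma\) by~\eqref{stay}. Azuma's inequality yields
\begin{equation}\label{azuma}
\textstyle\Pr_z[\tau\leq\ell(z)]\leq\exp(-\Omega(J/\log n))\leq 1/n.
\end{equation}

Set \(s_0=0\), and \(s_{i+1}=s_i+\ell(z_{s_i})\) as long as \(s_i<\tau\). Let \(I\) be the number of \(i\) with \(s_i<\tau\). Consider those \(i\) for which \(2^j\leq\nu(z_{s_i})<2^{j+1}\). Each has \(s_{i+1}-s_i\geq2^j/(2J)\), and after each of them the walk exits within \(2^{j+1}\) steps with probability at least \(1/2\). So their expected number is \(O(J)\), and \(\mathbb EI=O((\log n)^3)\).

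By~\eqref{azuma}, the time \(\tau-1\) is one of the \(s_i\) except with probability \(\mathbb EI/n\). The time \(s_{i+1}\) is known at time \(s_i\). Hence if \(z_{s_i}\) is far from \(w'\), then so is \(z_{s_{i+1}}\), except with conditional probability \(2\gamma\). The event in~\eqref{exitclaim} therefore fails with probability at most \((1/n+2\gamma)\mathbb EI\leq1/2\).
\end{proof}

For the relation that mixes most slowly, each neighborhood is in turn controlled by a few points.

\begin{lemma}\label{slow}
Let \(R\) minimize \(g(R)\) among the nondiagonal relations. There is a universal \(c>0\) such that if \(g(R)\leq c/(\log n)^3\), then for every \(x\) some \(O((\log n)^3)\) points distinguish all pairs of \((R\cup R^T)\)-neighbors of \(x\).
\end{lemma}
\begin{proof}
Write \(P=P_R\) and \(g=g(R)\). Let \(E\in\mathcal A\) be the projection onto the \((1-g)\)-eigenspace of \(P\), and let \(v_u\) be the \(u\)-th column of \(E\), normalized to length one. For \((u,u')\) in a nondiagonal relation \(R'\) we have
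\[ \tfrac14\|v_u-v_{u'}\|^2=\tr\bigl(E(I-P_{R'})\bigr)/\tr E\geq g(R')\geq g, \]
with equality throughout if \(R'=R\). So distinct vectors \(v_u\) are at distance at least \(\delta=2\sqrt g\), and neighbors are at distance exactly \(\delta\).

Let \(t=\lceil C(\log n)^3\rceil\) for a large constant \(C\). We may assume that \(tg\leq1/2\). Along the walk \((u_s)\), the difference \(v_{u_{s+1}}-v_{u_s}\) is the sum of the drift \(-gv_{u_s}\) and a martingale difference of norm at most \(2\delta\). The total drift has norm at most \(tg\leq\delta\sqrt t\). Expanding the fourth power of the norm of the martingale one step at a time, we get
\begin{equation}\label{fourth}
\mathbb E\|v_{u_t}-v_{u_0}\|^4=O(t^2\delta^4).
\end{equation}

Let \(z\neq z'\) be neighbors of \(x\), and put \(F(u)=\langle v_z-v_{z'},v_u\rangle\). Then \(PF=(1-g)F\), \(F(x)=0\) and \(F(z)-F(z')\geq\delta^2\). With \(p=P^t_z\) and \(q=P^t_{z'}\), the Cauchy--Schwarz inequality gives
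\[ \delta^2/2\leq\sum_u(p(u)-q(u))F(u)\leq\hel(p,q)\Bigl(2\sum_u(p(u)+q(u))F(u)^2\Bigr)^{1/2}. \]
By Lemma~\ref{smooth}(1), \(\sum(p+q)F^2=\Omega(\delta^4t/\log n)\). On the other hand, \(|F(u)|\leq2\delta\|v_u-v_x\|\), so \(\sum(p+q)F^4=O(\delta^8t^2)\) by~\eqref{fourth}. Hence the support of \(F\) has \((p+q)\)-measure \(\Omega((\log n)^{-2})\), with a constant independent of \(C\).

Both \(p\) and \(q\) are at squared Hellinger distance \(O(C^{-1}(\log n)^{-2})\) from \(P^t_x\). So for large \(C\) the support of \(F\) also has \(P^t_x\)-measure \(\Omega((\log n)^{-2})\). Every point of the support distinguishes \(z\) and \(z'\), and the sampling principle finishes the proof.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{expand}.}
Let \(\epsilon=c/(T(\log n)^2)\) for a small constant \(c\). Some \(O(T(\log n)^3)\) points distinguish all pairs with \(\rho>\epsilon\). If they do not form a base, then Lemma~\ref{mixing} applies to their pointwise stabilizer and gives~(1).

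If~(2) fails and \(C\) is large, then by~\eqref{gap} the hypothesis of Lemma~\ref{slow} holds for some \(R\). By Lemma~\ref{exit} and sampling, there are \(O((\log n)^2)\) points \(x\) whose \((R\cup R^T)\)-neighbors together distinguish all pairs. For each such \(x\), an automorphism fixing \(x\) and the points from Lemma~\ref{slow} fixes all neighbors of \(x\). This gives a base of size \(O((\log n)^5)\). \qed

\section{Proof of Theorem~\ref{abelian}}\label{sabelian}

The configuration of rank two is a sandwich, so let the rank be at least three. With \(C\) from Theorem~\ref{expand}, put
\[ d=\lceil C(\log n)^3\rceil,\qquad Q=\lceil1000\,d\log n\rceil,\qquad \eta=Q^{-C_0}, \]
where \(C_0\) is a large universal constant. By Theorem~\ref{expand} with \(T=1/\eta\), we may assume that \(\gamma\leq\eta\) and that for every nondiagonal \(R\)
\begin{equation}\label{E}
\text{if } |S|\leq n/2, \text{ then at least } |S|k_R/d \text{ arcs of } R \text{ leave } S.
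\end{equation}
We suppose that \(\Aut(\X)\) has an abelian subgroup of order greater than \(2^{Q^{70}/\eta}\), and prove that \(\X\) is a Cameron sandwich.

A quantity is \emph{negligible} if it is at most \(Q^{c_1}\eta^{c_2}\), where \(c_1,c_2>0\) are universal and independent of \(C_0\). We take \(C_0\) so large that the finitely many negligible quantities below are less than \(Q^{-100}\). Note that \(\mu/k\), \(1/k\) and \(1/k_R\) are negligible.

\subsection{Atoms and characters}

A \emph{clique} is a set of pairwise near points. A point outside a maximal clique is far from one of its members, so it is near at most \(\mu\) of them. In particular, two maximal cliques share at most \(\mu\) points.

\begin{lemma}\label{atoms}
There is \(\theta\in[Q^{-20},2Q^{-20}]\) such that the maximal cliques of size greater than \(\theta k\), called \emph{atoms}, have the following properties.
\begin{enumerate}
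\item The number of atoms containing \(z\) and \(x\) depends only on \(r(z,x)\). In particular, all points lie in the same number \(A\leq2/\theta\) of atoms, possibly zero.
\item For each \(z\), all but a negligible proportion of the points \(y\in N(z)\) share an atom with \(z\) or satisfy \(|N(z)\cap N(y)|\leq3Q^{-20}k\).
\end{enumerate}
\end{lemma}
\begin{proof}
Fix \(z\), put \(\epsilon=\eta^{1/4}\), and write \(Y_y=N(z)\cap N(y)\). Call \(y\in N(z)\) \emph{regular} if \(Y_y\) contains at most \(2\epsilon^2k^2\) ordered far pairs. Each far pair lies in at most \(\mu\) sets \(Y_y\), so at most \(\epsilon^2k\) points are irregular.

Let \(y\) be regular with \(|Y_y|\geq Q^{-20}k\). All but \(2\epsilon k\) points of \(Y_y\) are far from at most \(\epsilon k\) points of \(Y_y\). Any two such points have more than \(\mu\) common near points, so they are near. Thus one maximal clique through \(z\) and \(y\) has size between \(|Y_y|-2\epsilon k\) and \(|Y_y|\), and any other has size at most \(2\epsilon k+\mu\).

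Choose \(\theta\) so that fewer than \(Q^{-20}k/2\) points \(y\in N(z)\) have \(|Y_y|/k\in[\theta,\theta+5\epsilon]\). This number does not depend on \(z\). By the previous paragraph, no maximal clique has size in \([\theta k,(\theta+3\epsilon)k]\). Hence a regular \(y\) shares an atom with \(z\) if and only if \(|Y_y|>(\theta+3\epsilon)k\), and the atom is then unique. This proves~(2).

The atoms through \(z\) are almost disjoint subsets of \(N(z)\), so there are at most \(2/\theta\) of them. Consider the sum of \(1/|Y_y|\) over those \(y\in N(z)\cap N(x)\) with \(|Y_y|>(\theta+3\epsilon)k\). It depends only on \(r(z,x)\). Up to negligible errors, an atom through \(z\) contributes \(1\) if it contains \(x\) and \(0\) otherwise, and the irregular points contribute nothing. This proves~(1).
\end{proof}

Let \(\Omega\) be the set of atoms, so \(|\Omega|\leq An/(\theta k)\leq n\). Let \(H\leq\Aut(\X)\) be abelian, and write its character group additively. For a point or an atom \(v\), let \(U_v\) be the group of characters which are trivial on the stabilizer \(H_v\). Then \(U_v\) depends only on the orbit of \(v\), and its order is the size of that orbit. So at most \(n\) characters lie in the groups \(U_x\), \(x\in V\), and the same holds for the groups \(U_\alpha\), \(\alpha\in\Omega\). Put
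\[ \hU_x=U_x+\sum_{\alpha\ni x}U_\alpha. \]
This is the annihilator of the subgroup fixing \(x\) and all atoms through \(x\).

Points \(x,y\) are \emph{linked} if \(U_x\cap U_y\neq0\). If they are not linked, then \(H=H_xH_y\), and so \(r(x^h,y)=r(x,y)\) for all \(h\in H\).

\begin{lemma}\label{stable}
There is an abelian group \(1\neq H\leq\Aut(\X)\) such that, for any sum \(W\) of at most \(Q^{25}\) groups \(\hU_x\), at most \(\eta n\) points \(y\) satisfy \(\hU_y\cap W\neq0\).
\end{lemma}
\begin{proof}
Start with the given large abelian subgroup. If some \(W\) violates the conclusion, pass to the subgroup on which \(W\) is trivial. This replaces \(\hU_y\) by \((\hU_y+W)/W\), so the mean of \(\log|\hU_y|\) drops by more than \(\eta\). As \(|\hU_y|\leq n^{A+1}\), there are at most \((A+1)(\log n)/\eta\) steps, each of index at most \(n^{(A+1)Q^{25}}\). The total index is less than \(2^{Q^{70}/\eta}\).
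\end{proof}

We fix this group \(H\). In particular, every point is linked to at most \(\eta n\) points. Both contradictions below will come from the next lemma.

\begin{lemma}\label{chain}
Let \(\mathcal B\) be a set of at most \(n\) characters. There is no nonempty set \(\mathcal S\subseteq V\times\mathcal B\) with the following property: for every \((x,\beta)\in\mathcal S\), at least \(Q^{-21}n\) points \(x'\) occur in a pair \((x',\beta')\in\mathcal S\) with \(0\neq\beta'-\beta\in\hU_x\).
\end{lemma}
\begin{proof}
Suppose that \(\mathcal S\) exists. Fix \((x_0,\beta_0)\in\mathcal S\), and choose independent uniform points \(x_1,\dots,x_T\), where \(T=Q^{25}\). By Lemma~\ref{stable}, the sum \(\hU_{x_0}+\dots+\hU_{x_T}\) is direct with probability at least \(1-T\eta\). By Chernoff's bound, with probability at least \(1/2\) every pair in \(\mathcal S\) has at least \(Q^4/2\) indices \(j\) for which \(x_j\) is an admissible choice of \(x'\). Fix a sample with both properties.

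Let \(t=\lfloor\log n\rfloor+1\). Starting from \((x_0,\beta_0)\), make \(t\) steps with distinct indices \(j_1,\dots,j_t\in\{1,\dots,T\}\), followed by one arbitrary step. The last character has the form
\[ \beta_0+\chi_0+\chi_{j_1}+\dots+\chi_{j_t},\qquad 0\neq\chi_j\in\hU_{x_j}, \]
so it determines the set \(\{j_1,\dots,j_t\}\). There are at least \((2t)^t\) possible sequences, and hence at least \(2^t>n\) such sets. This contradicts \(|\mathcal B|\leq n\).
\end{proof}

\subsection{The exchange property}

Put \(D(z,x)=N(z)\setminus N(x)\), and let \(\delta\) be the minimum of \(|D(z,x)|\) over \(z\neq x\). Applying~\eqref{E} to the sets \(N(y)\) and counting twice gives \(\delta\geq k/d\). In this subsection and the next, \(R\) is a relation on which the minimum is attained and \(\Delta=R\cup R^T\). For an arc \((z,x)\in\Delta\) put
\[ a=[U_z:U_z\cap U_x],\qquad b=[U_x:U_z\cap U_x]. \]
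For \(y\in D(z,x)\), call the triple \((x,z,y)\) \emph{exact} if
\[ U_z=(U_z\cap U_x)\oplus(U_z\cap U_y). \]

\begin{lemma}\label{exchange}
Choose \((z,x)\in\Delta\) and then \(y\in D(z,x)\) uniformly, and put \(B=U_z\cap U_y\). Outside an event of negligible probability, either \((x,z,y)\) is exact, or \(b\geq2\) and \(2b\leq|B|\leq a\).
\end{lemma}
\begin{proof}
By coherence, \((x,y)\) is a uniform far pair, so it is linked with probability at most \(2\eta\). We discard this event. Then \(B\cap U_x=0\) and \(|B|\leq a\), and the triple is exact if \(a=1\).

Let \(\zeta=\sqrt\eta\). Call \((z,x)\) \emph{clean} if at most \(\zeta\delta\) points of \(D(z,x)\) are linked to \(x\), and at most \(\zeta\delta\) points of \(D(x,z)\) are linked to \(z\). This property is \(H\)-invariant and fails with probability at most \(4\zeta\). Condition on \(z\), on \(U'=U_z\cap U_x\neq U_z\), and on the arc being clean. Then \(x\) is uniform in
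\[ X=\{x\in\Delta(z)\mid (z,x)\text{ is clean and }U_z\cap U_x=U'\}. \]
The set \(Z=z^{H_x}\) has size \(a\) and is the same for all \(x\in X\). All pairs in \(Z\times X\) are clean arcs of \(\Delta\).

Define \(f(y)=|Z\cap N(y)|/a\) and \(g(y)=|X\cap N(y)|/|X|\). Summing over \(y\in V\), we have \(\sum f(1-g)=\sum g(1-f)=\delta\). The minimality of \(\delta\) gives
\begin{equation}\label{mindist}
\sum f(1-f)\geq\delta(1-1/a),\qquad\sum g(1-g)\geq\delta(1-1/|X|).
\end{equation}
Therefore \(\sum(f-g)^2\leq\delta/a+\delta/|X|\).

Let \(\Lambda\) be the set of points linked to \(z\). Outside \(\Lambda\) the function \(f\) takes only the values \(0\) and \(1\), and \(\sum_\Lambda g(1-f)\leq\zeta\delta\) by cleanness. So the points outside \(\Lambda\) with \(f=0\) have total \(g\)-weight at least \((1-\zeta)\delta\). Since nonzero values of \(g\) are at least \(1/|X|\), we obtain
\[ \sum_\Lambda(f-g)^2\leq\delta/a+\zeta\delta/|X|. \]
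Let \(\Lambda_0=\{y\in\Lambda\mid f(y)>0,\ g(y)\leq\sqrt\zeta f(y)\}\). The sum of \(f(1-f)\) outside \(\Lambda_0\) is at most \(\sqrt\zeta\delta\). On \(\Lambda_0\) we have \(1-f\leq1-1/a\), so~\eqref{mindist} and \(a\geq2\) give \(\sum_{\Lambda_0}f\geq(1-2\sqrt\zeta)\delta\). Also \(f^2\leq(1+3\sqrt\zeta)(f-g)^2\) on \(\Lambda_0\). Hence
\[ \sum_{\Lambda_0}f(af-1)\leq\delta\bigl(5\sqrt\zeta+2\zeta a/|X|\bigr). \]
Translate our random triple by a uniform element of \(H_x\). This does not change \(f(y)\), and the translated point \(y\) has distribution \(f(1-g)/\delta\), which gives \(\Lambda_0\) measure at least \(1-3\sqrt\zeta\). By Markov's inequality, outside an event of negligible probability,
\[ af(y)-1\leq5\zeta^{1/4}+2\zeta^{3/4}a/|X|. \]
The annihilator of \(U'+B\) is \(H_zH_x\cap H_zH_y\), so the orbit of \(z\) under it lies in \(Z\cap N(y)\). The size of this orbit is \([U_z:U'+B]=a/|B|\), which is therefore at most \(af(y)\). If the triple is not exact, then \(a/|B|\geq2\), and the last inequality gives
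\begin{equation}\label{inexact}
|B|\geq\zeta^{-3/4}|X|/8.
\end{equation}
Since \(X\) contains the orbit \(x^{H_z}\) of size \(b\), we get \(|B|\geq2b\).

It remains to exclude \(b=1\), that is, \(U_x<U_z\). Let \((z,x)\) and \((z,x')\) be clean, with \(U_x\leq U_z\) and \(U_x\not\leq U_{x'}\). Choose \(h\in H_{x'}\) moving \(x\). The set \(D(x,x^h)\) has at least \(\delta\) points, all linked to \(x\) and hence to \(z\). By cleanness, at most \(\zeta\delta\) of them lie in each of the sets \(D(x,z)\), \(D(z^h,x^h)\) and \(D(x',z^h)\). The others lie in \(N(z)\), outside \(N(z^h)\), and outside \(N(x')\). So they belong to \(D(z,x')\setminus D(z,x)\), and thus \(|D(z,x)\cap D(z,x')|\leq3\zeta\delta\).

As \(\delta\geq k/d\), the clean arcs at \(z\) with \(b=1\) give at most \(2d\) different groups \(U_x\). Hence the probability that \(b=1\) and \(|X|<\sqrt\zeta|\Delta(z)|\) is negligible. Otherwise \(|X|\geq\sqrt\zeta a\), because \(Z\subseteq\Delta(x)\), and~\eqref{inexact} contradicts \(|B|\leq a\).
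\end{proof}

\subsection{Most near pairs share an atom}

Let \(L\) be the set of near pairs which share no atom. It is a symmetric union of relations. Put \(\lambda=Q^{-4}\).

\begin{proposition}\label{light}
We have \(|L(z)|<\lambda k\).
\end{proposition}
\begin{proof}
Suppose not. Applying~\eqref{E} to the sets \(L(y)\) and counting twice, we get \(|L(z)\setminus L(x)|\geq\lambda k/d\) for all \(z\neq x\). At most \(A\mu\) points of \(L(z)\) share an atom with \(x\), since such an atom does not contain \(z\). Thus
\begin{equation}\label{firstexit}
|L(z)\setminus N(x)|\geq\lambda k/(2d)\quad\text{for all } z\neq x.
\end{equation}

Let \(S\) be the set of points moved by \(H\). If \(z^h\neq z\), then \(L(z)\setminus N(z^h)\subseteq S\). By~\eqref{firstexit} and Lemma~\ref{atoms}(2), this set contains at least \(\lambda^2k^2/(8d^2)\) ordered far pairs. Summing over \(z\in S\) gives \(|S|\lambda^2k^2/(8d^2)\leq|S|^2\mu\), so \(|S|\geq\lambda^2n/(16d^2)\). The points with a given nonzero group \(U_z\) form a set of size at most \(\eta n\). Applying~\eqref{E} to these sets, we find that for a uniform arc of \(\Delta\)
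\begin{equation}\label{active}
\Pr[U_z\neq U_x]\geq\lambda^2/(16d^3).
\end{equation}

A \emph{quadruple} will mean a tuple \((x,z,y,x^*)\) with
\[ (z,x)\in R,\quad (y,x^*)\in R^T,\quad (z,y)\in L,\quad y\notin N(x),\quad z\notin N(x^*). \]
Fix \((z,x)\in R\). By~\eqref{E}, at least a \(1/d\) fraction of the arcs \((y,x^*)\in R^T\) starting in \(L(z)\setminus N(x)\) leave this set. By~\eqref{mu}, at most a \(2\gamma\) fraction end in \(N(x)\). At most \(A\mu k_R\) end in a point sharing an atom with \(z\), by the bound \(A\mu\) above and double counting. The rest give quadruples. So there are at least \(Q^{-6}nkk_R^2\) quadruples.

Choose a quadruple uniformly, and reverse it with probability \(1/2\). By coherence, each of \((z,x)\) and \((y,x^*)\) is then uniform in \(\Delta\). The distributions of \((x,z,y)\) and \((x^*,y,z)\) are at most \(Q^6\) times the distribution in Lemma~\ref{exchange}, so the lemma applies to both.

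Call an arc \emph{safe} unless \(2\leq b\leq a/2\), and let \(\Phi(s)\) be the probability that an arc of \(\Delta\) is safe and has \(2\leq a\leq s\). If \(U_z\neq U_x\), then \((z,x)\) or \((x,z)\) is safe with \(a\geq2\). By~\eqref{active} and \(\Phi(1)=0\), some power of two \(s\) satisfies
\[ \Phi(s)-\Phi(s/2)\geq\frac{\lambda^2}{64d^3\log n}\geq3Q^{-11}. \]
We now ignore the negligible events of Lemma~\ref{exchange}. With probability \(\Phi(s)\) the arc \((z,x)\) is safe with \(2\leq a\leq s\). Then \((x,z,y)\) is exact and \(2\leq|U_z\cap U_y|\leq s\). If in addition \((x^*,y,z)\) is not exact, then the reversed arc \((x^*,y)\) is safe and its parameter \(a\) lies in \([2,s/2]\). The latter event has probability \(\Phi(s/2)\).

Call a quadruple \emph{good} if both triples are exact, \(U_z\cap U_y\neq0\), at most \(Q^{-19}k\) points of \(N(z)\) are linked to \(y\), and at most \(Q^{-19}k\) points of \(N(y)\) are linked to \(z\). The last two conditions fail with negligible probability. Indeed, the points of \(N(z)\) near \(y\) are bounded by Lemma~\ref{atoms}(2), and there are at most \(\eta n^2\mu\leq2\eta nk^2\) triples \((z,y,y')\) in which \(y,y'\in N(z)\) are far and linked. So at least \(2Q^{-17}nkk_R^2\) quadruples are good.

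Regard the good quadruples as the edges of a bipartite graph between a copy of \(R\) and a copy of \(R^T\). It has \(2nk_R\) vertices, so it contains a nonempty subgraph of minimum degree at least \(Q^{-17}kk_R\). Let \(\mathcal S\) consist of the pairs \((x,\beta)\) such that \(0\neq\beta\in U_z\cap U_y\) for some edge \((x,z,y,x^*)\) of this subgraph, read in either direction.

Take such a pair. At least half of the edges \((x,z,y',x')\) at the vertex \((z,x)\) have \(y'\) not linked to \(y\). For each of them, exactness gives \(\beta=\chi+\beta'\) with \(\chi\in U_x\) and \(\beta'\in U_z\cap U_{y'}\). Here \(\beta'\neq0\) because \(\beta\notin U_x\), and \(\chi\neq0\) because \(\beta\notin U_{y'}\). So \((x',\beta')\in\mathcal S\) and \(0\neq\beta'-\beta\in\hU_x\). As \(x'\) is far from \(z\), it arises at most \(2\gamma k_R\) times by~\eqref{mu}. Thus at least \(Q^{-17}n/4\) points \(x'\) arise, contrary to Lemma~\ref{chain}.
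\end{proof}

\subsection{Points as sets of atoms}

Proposition~\ref{light} shows that \(A\geq1\). Lying in the same atoms is an equivalence relation on \(V\) and a union of relations, so it is trivial by primitivity. From now on we identify each point with the set of its \(A\) atoms. The group \(H\) acts faithfully on \(\Omega\), so \(U_\alpha\neq0\) for some atom \(\alpha\).

Let \(s\) be the minimum of \(|z\setminus x|\) over \(z\neq x\), and let \(R\) now be a relation on which it is attained. For an atom \(\alpha\) with \(U_\alpha\neq0\), call \((z,x)\in R\) an \emph{\(\alpha\)-arc} if \(\alpha\in z\setminus x\), \(U_\alpha\cap\hU_x=0\), and \(U_\alpha\cap U_{\alpha'}=0\) for all other atoms \(\alpha'\in z\).

\begin{lemma}\label{arcs}
If \(U_\alpha\neq0\), then at least \(Q^{-21}n\) points \(x\) are heads of \(\alpha\)-arcs.
\end{lemma}
\begin{proof}
By~\eqref{E}, at least \(\theta kk_R/d\) arcs leave the clique \(\alpha\). A point \(x\) outside it is far from some point \(y\) of \(\alpha\), and the clique lies in \(N(y)\). So \(x\) is the head of at most \(2\gamma k_R\) of these arcs.

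By Lemma~\ref{stable}, the set \(\Lambda=\{x\mid U_\alpha\cap\hU_x\neq0\}\) has size at most \(\eta n\). Hence at most \(2\eta kk_R\) of the arcs end in \(\Lambda\). If the tail \(z\) violates the last condition for an atom \(\alpha'\), then \(z\) is near at least \(\theta k/2\) points of \(\Lambda\) outside \(\alpha\). Each point outside \(\alpha\) is near at most \(\mu\) of its points, so there are at most \(4\eta k/\theta\) such \(z\). Thus at least half of the arcs are \(\alpha\)-arcs, and they have at least \(\theta n/(4d)\) heads.
\end{proof}

\begin{lemma}\label{sone}
We have \(s=1\), and disjoint points are far.
\end{lemma}
\begin{proof}
Suppose that \(s\geq2\). Let \(\mathcal S\) consist of the pairs \((x,\beta)\) such that, for some \(\alpha\), we have \(0\neq\beta\in U_\alpha\) and there is an \(\alpha\)-arc \((z,x)\). Given such a pair, choose another atom \(\alpha'\in z\setminus x\).

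Let \(h\in H\) fix \(\alpha'\) and all atoms of \(x\). Then \(|z\setminus z^h|<s\), so \(z^h=z\). Hence \(\alpha^h\in z\), and since \(U_{\alpha^h}=U_\alpha\), we get \(\alpha^h=\alpha\). This shows that \(U_\alpha\leq\hU_x+U_{\alpha'}\). Write \(\beta=\chi+\beta'\) accordingly. Both summands are nonzero by the definition of an \(\alpha\)-arc. Now \((x',\beta')\in\mathcal S\) for every head \(x'\) of an \(\alpha'\)-arc, and Lemma~\ref{arcs} contradicts Lemma~\ref{chain}. So \(s=1\).

Every arc of \(R\) leaves exactly one atom and enters exactly one. Summing~\eqref{E} over the atoms gives \(A\leq d\). Next we sum the size of the entered atom over all arcs. The sum is at least
\[ \sum_\alpha|\alpha|^2k_R/d\geq nkk_R/(2d), \]
by~\eqref{E} and Proposition~\ref{light}. It is at most \(nA\sum_\alpha|\alpha|=n^2A^2\), since each atom is entered by at most \(A\) arcs from a given point. Therefore \(k_R\leq2d^3n/k\).

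Suppose that \(L\neq\varnothing\). A point disjoint from \(y\) has at most \(A^2<k_R/d\) out-neighbors meeting \(y\). So by~\eqref{E} some arc leads from \(L(y)\) to a point far from \(y\). By coherence, every point far from \(y\) is the head of such an arc, and thus \(n/2\leq|L(y)|k_R\). Then \(|L(y)|\geq k/(4d^3)\geq\lambda k\), contrary to Proposition~\ref{light}.
\end{proof}

\subsection{Recognizing a sandwich}

We abbreviate \((x\setminus\{\alpha\})\cup\{\alpha'\}\) to \(x-\alpha+\alpha'\). By Lemmas~\ref{arcs} and~\ref{sone}, there are a point \(z\), an atom \(\alpha_0\in z\) and an element \(h\in H\) which moves \(\alpha_0\) and fixes the other atoms of \(z\). Put \(z'=z^h\) and \(R_0=r(z,z')\), and let \(\Delta\) now denote the connected graph \(R_0\cup R_0^T\). Its valency \(k_\Delta\) is at least \(1/(2\eta)\). Adjacency, written \(\sim\), refers to \(\Delta\). Adjacent points differ in one atom, and clearly \(A\geq2\). A \emph{star} is the set of all points containing a given set of \(A-1\) atoms.

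\begin{lemma}\label{removable}
For every point \(x\) and every \(\alpha\in x\), at least \(k_\Delta/(3A)\) neighbors of \(x\) do not contain \(\alpha\).
\end{lemma}
\begin{proof}
For \((x,x')\in R_0\), the number of \(u\in R_0(x)\) with \(|u\cap x'|\geq A-1\) is constant. It is at least \(k_{R_0}/A\), as we see by taking \(x'\) in the star containing most of \(R_0(x)\). Fewer than \(A\) of these points \(u\) lie outside the star through \(x\) and \(x'\). The same applies to \(R_0^T\). So the bound holds whenever \(\alpha\) is \emph{removable} from \(x\), that is, whenever some neighbor of \(x\) omits it.

If \(x\cap w=\{\alpha\}\), it follows that \(\alpha\) is removable from \(x\) if and only if \(x\) has a neighbor disjoint from \(w\). This condition depends only on \(r(x,w)\). Consider the following property of an edge \((x,x')\): there is \(w\) with \(|w\cap x|=|w\cap x'|=1\) such that exactly one of \(x,x'\) has a neighbor disjoint from \(w\). The edge \((z,z')\) does not have it, because the exchanged atoms are both removable and \(h\) fixes the others. By coherence, no edge has it.

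Any \(\alpha\in x\cap x'\) lies in a point \(w\) containing no other atom of \(x\cup x'\), since \(\theta k>(A+1)\mu\). So an atom which is not removable from \(x\) belongs to each neighbor of \(x\) and is not removable from it. By connectivity it would belong to all points, which is absurd.
\end{proof}

\begin{lemma}\label{blind}
If \(x\sim x'=x-\alpha+\alpha'\) and \(\alpha,\alpha'\notin w\), then \(r(x,w)=r(x',w)\).
\end{lemma}
\begin{proof}
Fix a relation \(R'\). Join \(w\in R'(z)\) to a point \(y\) far from \(z\) if \(w\subseteq z\cup y\). This bipartite graph is biregular by coherence. It has an edge, since by Lemma~\ref{removable} we can remove the atoms of \(w\cap z\) one by one, and disjoint points are far. So by Lemma~\ref{stable}, all but a \(2\eta\) fraction of the points \(w\in R'(z)\) are joined to some \(y\) with \(\hU_y\cap\hU_z=0\).

For such \(y\), some \(h'\in H\) fixes the atoms of \(y\) and agrees with \(h\) on the atoms of \(z\). In particular \(\alpha_0^h\notin z\cup y\). If \(|w\cap z|=|w\cap z'|\), then \(\alpha_0\notin w\), so \(h'\) fixes \(w\) and \(r(z,w)=r(z',w)\). The same argument works with \(z\) and \(z'\) interchanged. By coherence and double counting we obtain the following for all \(x\) and \(w\):
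\begin{equation}\label{sticky}
\bigl|\{u\in\Delta(x)\mid |u\cap w|=|x\cap w|,\ r(u,w)\neq r(x,w)\}\bigr|\leq2\eta k_\Delta.
\end{equation}

Now let \(x,x',w\) be as in the statement, and consider the neighbors \(u\neq x'\) of \(x\) in the star through \(x\) and \(x'\). There are at least \(k_\Delta/(3A)-1\) of them. By~\eqref{sticky} with \(x'\) in place of \(w\), all but \(2\eta k_\Delta\) are adjacent to \(x'\). The new atom of \(u\) lies in \(w\) for at most \(A\) of them. Applying~\eqref{sticky} to \((x,w)\) and to \((x',w)\), we find \(u\) with \(r(x,w)=r(u,w)=r(x',w)\).
\end{proof}

By Lemma~\ref{blind}, two neighbors of \(x\) in a star through \(x\) are adjacent. So \(\Delta\) induces a disjoint union of complete graphs on each star. We call these \emph{lines}. Each line has at least \(k_\Delta/(3A)\) points. All edges have the same number of common neighbors, and fewer than \(A\) of these are off the line through the edge. Hence the sizes of any two lines differ by less than \(A\).

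\begin{lemma}\label{square}
Let \(x-\alpha+\alpha'\) and \(x-\beta+\beta'\) be neighbors of \(x\), where \(\alpha\neq\beta\) and \(\alpha'\neq\beta'\). Then \(x-\alpha-\beta+\alpha'+\beta'\) is a point adjacent to both of them.
\end{lemma}
\begin{proof}
Fix a set \(F\) of \(A-2\) atoms and write \(pq\) for \(F\cup\{p,q\}\). A \emph{corner} \((p,p';c)\) is a pair of adjacent points \(pc\sim p'c\). For a corner put
\[ B=\{b\neq p'\mid b=c\text{ or }pb\sim pc\},\qquad B'=\{b\neq p\mid b=c\text{ or }p'b\sim p'c\}. \]
The sizes of these sets differ by at most \(A\). Call \(b\in B\cup B'\) \emph{good} if \(b\in B\cap B'\) and \(pb\sim p'b\), and \emph{bad} otherwise. The atom \(c\) is good. It suffices to show that no corner has a bad atom.

By Lemma~\ref{blind}, the relation \(r(pb,p'b')\) is the same for all distinct \(b\in B\) and \(b'\in B'\). The possible common neighbors of \(pb\) and \(p'b'\) are \(pp'\), \(p'b\), \(pb'\) and \(bb'\). Whether \(pp'\) is one of them does not depend on \(b,b'\). The second is a common neighbor exactly when \(b\) is good, and the third exactly when \(b'\) is good. Let \(g\) be the indicator of good atoms, and let \(e(b,b')\) indicate that \(bb'\) is a common neighbor. Then
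\[ g(b)+g(b')+e(b,b')=\kappa \]
for a constant \(\kappa\geq1\). If there is a bad atom, then \(\kappa\leq2\), and we have one of two types.

\emph{Type 1: \(\kappa=1\).} Only \(c\) is good, and \(e(b,b')=1\) exactly when \(c\notin\{b,b'\}\).

\emph{Type 2: \(\kappa=2\).} If, say, \(b_0\in B\) is bad, then every \(b'\in B'\setminus\{b_0\}\) is good and has \(e(b_0,b')=1\). So each of \(B,B'\) has at most \(A+1\) bad atoms. For distinct good atoms, \(e(b,b')=0\).

Consider a corner of type 1. If \(b,b'\in B\cap B'\setminus\{c\}\) were distinct, then \(pb\sim bb'\sim p'b\) would make \(b\) good. So \(|B\cap B'|\leq2\). Choose \(b_0\in B\setminus\{c\}\) and \(b'\in B'\setminus B\). Then \((p,b';b_0)\) is a corner, and the line through \(b'b_0\) and \(p'b'\) contains all \(bb'\) with \(b\in B\setminus\{c\}\). These atoms \(b\) are good for the new corner, while \(c\) is bad for it because \(e(c,b')=0\). So the new corner has type 2, which gives \(cb\sim pc\) for all \(b\in B\setminus\{c\}\). By symmetry, \(cb\sim p'c\) for all \(b\in B'\setminus\{c\}\). The line through \(pc\) and \(p'c\) thus has at least \(|B|+|B'|-3\) points, which is too many. So type 1 does not occur.

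Consider a corner of type 2 with a bad atom \(b_0\in B\), and choose a good atom \(b'\). Again \((p,b';b_0)\) is a corner and \(b'b_0\sim p'b'\). Every other good atom \(b\) is bad for the new corner, because \(e(b,b')=0\). So the new corner has too many bad atoms to be of type 2, a contradiction.
\end{proof}

\begin{lemma}\label{product}
There are a partition \(\Omega=\Omega_1\cup\dots\cup\Omega_e\) with \(|\Omega_l|\geq k_\Delta/(3A)\) and positive integers \(a_l\) such that \(V\) consists of all sets having \(a_l\) atoms in \(\Omega_l\) for each \(l\). Two points are adjacent if and only if they differ in one atom.
\end{lemma}
\begin{proof}
Order the atoms of one point and carry the order along the edges of \(\Delta\), each new atom taking the position of the old one. Call the resulting \(A\)-tuples \emph{reachable}. For a reachable \(y\), let \(C_j(y)\) be the set of atoms which one move can put in position \(j\). By Lemma~\ref{square} and the definition of lines, an atom stays in \(C_j(\cdot)\) under every move which does not introduce it. Also, an atom removed from position \(j\) enters \(C_j(\cdot)\).

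Suppose that \(y,y'\) are joined by at most \(2A+1\) moves. Choose distinct atoms \(u_j\in C_j(y)\) avoiding all atoms on this path. Then \(u_j\in C_j(y')\), so each of \(y,y'\) is joined to \(u=(u_1,\dots,u_A)\) by \(A\) moves. By induction, any two reachable tuples are joined in this way. Following the path from \(y'\) through \(u\) to \(y\), we see that \(y'_j\in C_j(y)\) unless \(y'_j\in y\). So if \(C_j\) is the set of all atoms occurring in position \(j\), then \(C_j(y)=C_j\setminus y\). It follows that the reachable tuples are exactly the tuples of distinct atoms in \(C_1\times\dots\times C_A\).

If \(C_i\) and \(C_j\) share two atoms, we can put them in positions \(i,j\) in either order and obtain the same point \(y\). Then \(C_i\setminus y=C_j\setminus y\), and varying the other atoms of \(y\) gives \(C_i=C_j\).

Suppose that \(C_i\neq C_j\) share one atom \(\beta\). Choose \(\beta'\in C_j\) lying in no set \(C_l\neq C_j\). Take an edge \(y\sim y'=y-\beta+\beta'\) and a point \(x\) containing neither \(\beta\) nor \(\beta'\). By Lemma~\ref{blind} and coherence, \(\sum_{u\sim x}|u\cap y|=\sum_{u\sim x}|u\cap y'|\). So equally many neighbors of \(x\) contain \(\beta\) and \(\beta'\). These numbers are \(|\{l\mid\beta\in C_l\}|\) and \(|\{l\mid\beta'\in C_l\}|\), and the first is larger. This contradiction shows that the distinct sets \(C_j\) form the required partition.
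\end{proof}

We can now finish the proof of Theorem~\ref{abelian}. Since the sets \(\Omega_l\) are much larger than \(A\), Lemma~\ref{blind} shows that \(r(x,w)=\varphi(x\cap w)\) for some function \(\varphi\).

Let \(F\) be a subset of a point, and let \(\alpha\in F\) and \(\alpha'\notin F\) lie in the same \(\Omega_l\). Choose \(x\supseteq F\) with \(\alpha'\notin x\), put \(x'=x-\alpha+\alpha'\), and choose \(u\) with \(u\cap(x\cup x')=F\setminus\{\alpha\}\). As \(r(u,x)=r(u,x')\), the multiset of relations \(r(v,x)\) over \(v\sim u\) with \(|v\cap x|=|F|\) equals the corresponding multiset for \(x'\). The points \(v\) which acquire an atom of \(x\cap x'\) contribute equally to both. The remaining ones exist, and contribute \(\varphi(F)\) to the first and \(\varphi(F-\alpha+\alpha')\) to the second. So these two values agree. Hence \(r(x,y)\) is determined by the numbers \(t_l=|(x\setminus y)\cap\Omega_l|\).

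Let \(x\sim x'\) differ in \(\Omega_l\). They have \(|\Omega_l|-2\) common neighbors, so all \(\Omega_l\) have the same size \(m\). Exactly \((a_l-1)(m-a_l-1)\) neighbors of \(x'\) are at distance two from \(x\) and have four common neighbors with \(x\). As \(m>2A\), all \(a_l\) are equal too.

Finally, \(r(x,y)\) determines the distance \(\sum t_l\), and the number \(\sum t_l^2\) of neighbors of \(x\) which are closer to \(y\). So for each \(t\geq1\), the pairs for which one \(t_l\) equals \(t\) and the others vanish form a union of relations. The number of points which are in this union of relations with \(x\) and lie on a shortest path from \(x\) to \(y\) is \(\sum_l\binom{t_l}{t}^2\). These numbers determine the multiset \(\{t_1,\dots,t_e\}\). Thus \(\X\) is a Cameron sandwich. \qed

\section{Proof of Theorem~\ref{main}}\label{smain}

The \emph{thickness} of a group is the largest degree of an alternating group among its sections. We need the following elementary result of Pyber, see also~\cite[Section~4]{ps}.

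\begin{proposition}[{\cite[Lemma~3]{pyber2tr}}]\label{halving}
If a permutation group of degree \(n\) has thickness less than \(t\), where \(t\geq12\), then the pointwise stabilizer of some set of at most \(4t\) points has all its orbits of size at most \(n/2\).
\end{proposition}

\begin{lemma}\label{prim}
A primitive group \(K\) of degree at most \(n\) and thickness at most \(t\), where \(t\geq1\), satisfies \(\log|K|=O(t(\log n)^7)\).
\end{lemma}
\begin{proof}
Apply Theorem~\ref{expand} to the orbital configuration of \(K\), with the least admissible \(T\). If there is a base of size \(O((\log n)^6)\), we are done. Otherwise take a set \(\Sigma\) from Proposition~\ref{halving}. By Theorem~\ref{expand}(2), in each nondiagonal relation a proportion \(\Omega((\log n)^{-3})\) of the arcs join different orbits of the stabilizer of \(\Sigma\). Since \(K\) is transitive on each relation, the stabilizer of a random translate of \(\Sigma\) separates any given pair of points with probability \(\Omega((\log n)^{-3})\). Hence \(O((\log n)^4)\) translates form a base.
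\end{proof}

\noindent\emph{Proof of Theorem~\ref{main}.}
Suppose that \(\X\) is not a Cameron sandwich, and put \(G=\Aut(\X)\). By Theorem~\ref{abelian}, the abelian subgroups of \(G\) have order at most \(2^a\), where \(a\geq1\) is polylogarithmic in \(n\).

A group of order at most \(2^a\) has at most \(2^{a^2}\) automorphisms. In a nilpotent group, a maximal abelian normal subgroup contains its centralizer, and in a solvable group so does the Fitting subgroup. Hence the solvable subgroups of \(G\) have order \(2^{O(a^4)}\). The same bound holds for solvable sections, because a minimal subgroup mapping onto a solvable group has its kernel in the Frattini subgroup and so is solvable. Looking at Sylow 2-subgroups of alternating groups, we see that \(G\) has thickness \(O(a^4)\).

Next, a finite group \(G_0\) of composition length \(\ell\) has a solvable subgroup of order at least \(2^\ell\). To see this, let \(M\) be a minimal normal subgroup, with \(j\) simple factors, and let \(P\neq1\) be a Sylow subgroup of \(M\). Then \(|P|\geq2^j\), and the normalizer of \(P\) maps onto \(G_0/M\). By induction \(G_0/M\) has a solvable subgroup of order at least \(2^{\ell-j}\). Lift it to a solvable subgroup of the normalizer and multiply by \(P\).

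So \(G\) has composition length \(O(a^4)\). Each composition factor of a permutation group of degree \(n\) is a composition factor of a primitive group of degree at most \(n\) which is a section of it. Lemma~\ref{prim} now gives \(\log|G|=O(a^8(\log n)^7)\). \qed

\end{document}
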